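\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\reals{{\mathbb R}}
\def\eps{\varepsilon}

\title{On higher-order lenses in planar arrangements of algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $n$ real algebraic plane curves of bounded degree can be cut into
$O\big(n^{1+\frac{2}{(k+1)(k+2)}+\eps}\big)$ arcs, any two of which meet at most $k$ times. Up to the $\eps$, this exponent is best possible for every $k$. The result proves, in a stronger form, a conjecture of Zahl, who asked for the exponent $1+\frac1{k+1}$. It follows from a bound on the number of pairwise non-overlapping lenses with $k+1$ intersection points, which we obtain by repeatedly partitioning the space of curves and passing to lenses of smaller order.
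\end{abstract}

\section{Introduction}

Let $C$ be a set of $n$ real algebraic plane curves of degree at most $D$, no two of which share a component. After a rotation, $O(n)$ cuts turn $C$ into a set $F$ of $O(n)$ \emph{arcs}, each the graph of a real analytic function on an open interval. (A cut removes one point from one curve, and isolated points are ignored.) We identify an arc with its function. A \emph{lens of order $j$} consists of two distinct arcs $f,g\in F$ and a closed interval on which $f-g$ is defined and has at least $j$ zeros, counted with multiplicity. Two lenses \emph{overlap} if they share an arc and their intervals intersect.

We study how many pairwise non-overlapping lenses of order $k+1$ there can be. Up to a constant factor, this is the number of cuts needed to ensure that any two of the resulting pieces meet at most $k$ times.

Earlier work has concentrated on $k=1$. Tamaki and Tokuyama~\cite{TT} introduced the problem and gave the lower bound $\Omega(n^{4/3})$. For pseudo-circles, the upper bound was brought down to $O(n^{3/2})$ in \cite{ANPPSS,MT,JJMT}. For circles and parabolas, Chan and Zheng~\cite{CZ} have just obtained $O(n^{13/9+\eps})$. For general algebraic curves, Sharir and Zahl~\cite{SZ} proved the bound $O(n^{3/2}\operatorname{polylog}n)$.

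For general $k$, Zahl~\cite{Z1} conjectured that $O(n^{(k+2)/(k+1)+\eps})$ cuts suffice. He proved the corresponding bound for tangencies of order $k$ in~\cite{Z1}, and a discretized version of it in~\cite{Z2}. As far as we know, no cutting bound with an exponent below $3/2$, valid for all degrees $D$, has appeared for any $k$. We determine the correct exponent for every $k$. It is smaller than the conjectured one.

\begin{theorem}\label{thm:lens}
Let $j\ge2$ and $\eps>0$. Every set $\Lambda$ of pairwise non-overlapping lenses of order $j$ satisfies
$|\Lambda|=O\big(n^{1+\frac{2}{j(j+1)}+\eps}\big)$, where the constant depends only on $D$, $j$ and $\eps$.
\end{theorem}

\begin{theorem}\label{thm:cut}
Let $k\ge1$ and $\eps>0$. The curves of $C$ can be cut into
$O\big(n^{1+\frac{2}{(k+1)(k+2)}+\eps}\big)$ arcs, any two of which meet at most $k$ times. There are sets of $n$ graphs of polynomials of degree at most $k+1$ that require $\Omega\big(n^{1+\frac{2}{(k+1)(k+2)}}\big)$ cuts.
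\end{theorem}

The plan of the proof comes from the work of Ezra, Raz, Sharir and Zahl~\cite{ERSZ} on rich lenses of circles. They observe that non-overlapping lenses on one circle give independent directions in the space of circles. They then partition that space just finely enough to use up the richness, and apply the bound for ordinary lenses in each cell.

We use this plan to lower the \emph{order} of a lens. Consider the arcs that form lenses of order $j$ with a fixed arc, near an abscissa $\xi$. Together they behave like a single rich lens of order $j-1$. After some preparation, they form a chain in the space of arcs, pointing in the direction $(X-\xi)^{j-1}$. Any $j$ such directions are independent, so a partition that cuts a typical chain into $r$ pieces has about $r^j$ cells or more. In each cell we apply the bound for order $j-1$. This is the source of the number
\[
\gamma_j=j+(j-1)+\dots+1=\tfrac12 j(j+1).
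\]
The chains are not algebraic, so the partition is built from a tree instead of a polynomial, and it has to be repeated in a sequence of shrinking vertical slabs. Section~\ref{sec:prelim} sets up the bookkeeping, and Section~\ref{sec:tame} extracts what we need from the non-overlapping property. Section~\ref{sec:reduce} carries out the induction, and Section~\ref{sec:finish} completes the proof. Theorem~\ref{thm:cut} is derived in Section~\ref{sec:cut}.

\medskip\noindent\emph{Remarks.}\\
1. For $k=2,3,4$ the exponents are $7/6$, $11/10$ and $16/15$, in place of the conjectured $4/3$, $5/4$ and $6/5$.

\smallskip\noindent
2. Chan and Zheng~\cite{CZ} also combine slabs with a partition of parameter space. They use the fact that two parabolas forming non-overlapping lenses with a third one cross in the same slab. Corollary~\ref{cor:star} and Lemma~\ref{lem:star} are higher-order forms of that fact. The number $\gamma_j$ is familiar from the analysis of the moment curve; compare Christ~\cite{Ch}.

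\section{Preliminaries: Dimensions, windows, zeros and trees}\label{sec:prelim}

Suppose that Theorem~\ref{thm:lens} fails. Then there is a sequence of examples with $n\to\infty$ and $N:=|\Lambda|\ge n^{1+1/\gamma_j+\eps_0}$, for a fixed $\eps_0>0$. Enlarge the intervals of the lenses slightly, keeping the lenses non-overlapping, and pick a point $x$ in each interval so that all these points are distinct. We write a lens as $e=(f,g,x)$. A pair of arcs forms only $O(1)$ lenses of $\Lambda$.

\paragraph{Dimensions.}
To avoid repeated pigeonholing, we use coarse pseudofinite dimension; see Hrushovski~\cite[Section 2]{Hr} and Bays and Breuillard~\cite[Section 2]{BB}. Take a nonprincipal ultrapower, over the index set of our sequence, of the structure $(V_{\omega+\omega},\in)$ equipped with a well-ordering. Name $F$ and $\Lambda$ by constants. In this $\aleph_1$-saturated structure, cardinalities and all explicit constructions are definable, even if they involve arbitrary choices.

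From now on, arcs, coordinates and finite sets are those of the ultrapower. Dimensions, the ``times'' introduced below, the parameters $\eps,\eta$ and the constants in $O(\cdot)$ are ordinary real numbers. The words ``infinitely many'' have their ordinary meaning.

Let $\lg w$ denote the standard part of $\log w/\log N$. A \emph{base} is a countable set $B$ of parameters. Put
\[
\delta(a/B)=\inf\{\lg|X| : X\text{ is finite and definable over }B,\ a\in X\}.
\]
We say that $B$ \emph{determines} $a$ if $\delta(a/B)=0$. For example, every base determines every integer of size $O(\log N)$. A \emph{conjugate} of $a$ over $B$ is an element that satisfies the same formulas over $B$. If $a'$ is a conjugate of $a$, then every pair $(a,b)$ has a conjugate of the form $(a',b')$. We use the following standard facts about elements of finite dimension.
\begin{itemize}
\item[(D1)] $\delta(a,b/B)=\delta(a/B)+\delta(b/B,a)$. Enlarging the base does not increase $\delta$, and adding determined elements to it does not change $\delta$.
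\item[(D2)] $\delta(a/B)$ is the supremum of $\lg|X|$ over all finite sets $X$ of conjugates of $a$ over $B$. A nonempty finite set $X$ definable over $B$ has an element of dimension $\lg|X|$ over $B$.
\item[(D3)] For every base $A\supset B$, some conjugate $a'$ of $a$ over $B$ has $\delta(a'/A)=\delta(a/B)$. When $A=(B,a)$ we call $a'$ an \emph{independent conjugate}. By (D1), independence is symmetric. Hence, given a definable real function $\rho$, an independent conjugate can be chosen with $\rho(a')\le\rho(a)$, or with $\rho(a')\ge\rho(a)$.
\item[(D4)] If $\delta(a/B)>0$, there is an infinite sequence of distinct conjugates that is \emph{indiscernible}: any two increasing subsequences of the same finite length are conjugate over $B$.
\end{itemize}
We write $a\ll b$ if $b>0$ and $a\le N^{-c}b$ for some ordinary $c>0$. We write $a\lesssim b$ if $a\le N^cb$ for every ordinary $c>0$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Thus $\lesssim$ ignores powers of $\log N$.

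\paragraph{Windows.}
Fix a lens $e=(f,g,x)\in\Lambda$ with $\delta(e)=1$. Since $\delta(f),\delta(g)\le\lg n<\gamma_j/(\gamma_j+1)$, we have
\begin{equation}\label{eq:contra}
\delta(e/f)>\frac1{\gamma_j+1},\qquad \delta(e/g)>\frac1{\gamma_j+1}.
\end{equation}
Our goal is to contradict this.

For a rational \emph{time} $s\in[0,1]$, split the $N$ chosen points into consecutive groups of size $2^{\lfloor(1-s)\log_2N\rfloor}$, the last group possibly smaller. The convex hulls of the groups are the \emph{windows} of time $s$. Let $J_s=J_s(x)$ be the window containing $x$, and let $|J_s|$ be its length. As $\delta(J_s)\le s$ and $\delta(e/J_s)\le1-s$, we get $\delta(J_t/J_s)=t-s$ for $s<t$. At most $N^c$ windows of time $t$ inside $J_s$ are longer than $N^{-c}|J_s|$, so
\begin{equation}\label{eq:shrink}
|J_t|\ll|J_s|\qquad\text{for }s<t.
\end{equation}
For any base $B$, the \emph{profile} $s\mapsto\delta(J_s/B,f)$ is nondecreasing and $1$-Lipschitz, and we extend it to real $s$ by continuity. Its increment on $[s,t]$ is $\delta(J_t/B,f,J_s)$. If this is positive, we say that $f$ \emph{branches} in $[s,t]$ over $B$. Windows are always taken at rational times.

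\paragraph{Zeros.}
An arc $f$ lies on an irreducible curve $P(X,Y)=0$. Let $\Sigma(f)\subset\mathbb C$ be the set of the $O(1)$ zeros of the discriminant and the leading coefficient of $P$ with respect to $Y$. We assume that the initial cuts were made exactly above the real points of $\Sigma(f)$. The function $f$ continues analytically along any path that avoids $\Sigma(f)$. For $f\ne g$, the zeros of all continuations of $f-g$ lie in a set $Z(f,g)$ of $O(1)$ points, definable from $f$ and $g$. Fix $d=O(1)$ that bounds the number of these zeros in any disc, with multiplicity.

A point $z\in\mathbb C$ is \emph{near} an interval $J$ if $\operatorname{dist}(z,J)\lesssim|J|$. An arc $f$ is \emph{analytic near $J$} if it is defined on $J$ and no point of $\Sigma(f)$ is near $J$. Whenever we count the zeros of $f-g$ near $J$, it is understood that $f\neq g$, that both are analytic near $J$, and that complex zeros are included.

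Put $\|h\|_r=\max_{|z-x|\le r}|h(z)|$. For an interval $J\ni x$, put $\|h\|_J=\|h\|_{|J|}$.

\begin{lemma}\label{lem:zeros}
Let $f\ne g$ be arcs defined at $x$, let $h=f-g$, and let $R\gg r$. Suppose that the disc $|z-x|<R$ avoids $\Sigma(f)\cup\Sigma(g)$, and let $z_1,\dots,z_m$ be the zeros of $h$ in it. Then there is a constant $a$ such that $h(z)=a(1+u(z))\prod_i(z-z_i)$, where $\sup|u|\ll1$ on $|z-x|\le\sqrt{rR}$. Consequently
\[
\|h\|_r\asymp|a|\prod_i\max(r,|z_i-x|)\asymp\max_{0\le i\le d}|h^{(i)}(x)|\,r^i ,
\]
and the number of zeros with $|z_i-x|\lesssim r$ is the largest $i$ for which $|h^{(i)}(x)|r^i\asymp\|h\|_r$.
\end{lemma}
\begin{proof}
The function $U=h/\prod(z-z_i)$ has no zeros and is algebraic of bounded degree, so it is constant or $O(1)$-to-one. Hence every disc in the image of $\log U$ has radius $O(1)$. Bloch's theorem gives $|U'/U|=O(1/R)$ on $|z-x|\le R/2$, which proves the first claim. By Cauchy's estimates, the other claims reduce to the case of a polynomial, where they are the usual properties of the Newton polygon.
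\end{proof}

In particular, up to $\asymp$, the norm $\|h\|_J$ does not depend on which point of $J$ is the center.

\paragraph{Trees.}
The next two lemmas use the maximum norm. The first is a form of heavy-path decomposition. The second is proved by region growing, as in~\cite{LR}.

\begin{lemma}\label{lem:nest}
Let $a,b$ lie in a set $X\subset\reals^m$ of size $N^{O(1)}$ that is definable over $B$. There is an element $c$, determined by $(B,a)$ and also by $(B,b)$, such that every conjugate $(a',b')$ of $(a,b)$ over $(B,c)$ satisfies
$\|a-a'\|\lesssim\max(\|a-b\|,\|a'-b'\|)$.
\end{lemma}
\begin{proof}
If $a=b$, take $c=a$. Otherwise, by the one-third trick, one of $O(1)$ fixed shifted dyadic grids has a cube $Q\ni a,b$ of side $O(\|a-b\|)$. Let $2^l\le|Q\cap X|<2^{l+1}$. Let $c$ record the grid, the integer $l$, and the largest set of the form $Q^+\cap X$ with fewer than $2^{l+1}$ points, where $Q^+\supset Q$ is a cube of the grid. Either of $a,b$ determines $c$. The cube $Q'$ of a conjugate pair also contains at least $2^l$ points of this set. So $Q$ and $Q'$ intersect, and one of them contains the other.
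\end{proof}

\begin{lemma}\label{lem:tree}
A set $V\subset\reals^q$ of size $N^{O(1)}$ can be split into $O(\log N)$ classes with the following property. Each class is the leaf set of a binary tree whose internal nodes are labeled by coordinates. If two leaves are separated at a node $\nu$ with label $i$, then their $i$-th coordinates differ by $\gtrsim\operatorname{diam}\nu$. (A node is identified with its set of leaves.)
\end{lemma}
\begin{proof}
Put $L=\log_2(2|V|)$. Choose the coordinate of largest spread, and divide its range into $O(L^2)$ equal strips, with a sufficiently large constant. Some interior strip contains at most $1/(2L)$ times as many points as the smaller of its two sides. Indeed, otherwise the number of points passed would grow by a factor $1+1/(2L)$ per strip as we move from either end to the median. Delete the points of that strip, and recurse on the two sides with the same $L$.

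Charge the deleted points evenly to the smaller side. Each point is charged at most $L$ times, so at least half of $V$ survives. The survivors form one class, and we repeat the construction on the deleted points.
\end{proof}

For a node $\nu$ of such a tree, let $w_i(\nu)$ be the product of the ratios $|\text{parent}|/|\text{child}|$ over those steps of the path from the root to $\nu$ in which the parent has label $i$. Then
\begin{equation}\label{eq:weights}
\textstyle\prod_i w_i(\nu)\le|V|/|\nu|.
\end{equation}

\begin{corollary}\label{cor:kraft}
Let the tree be definable over $A$, and let $\nu$ be a node whose distinct conjugates over $A$ are disjoint. Suppose that among any infinitely many of these conjugates, some two are separated at a node with label $i$. Then $\delta(\nu/A)\le\lg w_i(\nu)$.
\end{corollary}
\begin{proof}
Otherwise, by (D2), there is a finite set $S$ of conjugates with $\sum_{\nu'\in S}1/w_i(\nu')\gg1$. At each node with label $i$, keep just one child, chosen with probability proportional to its size. A node $\nu'$ remains connected to the root with probability $1/w_i(\nu')$. So for some choice infinitely many members of $S$ remain, and no two of them are separated at a node with label $i$.
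\end{proof}

\section{First step: Consequences of the non-overlapping property}\label{sec:tame}

\begin{lemma}\label{lem:rolle}
Let $\omega>0$ and $G,F_1,F_2,\dots$ be smooth semi-algebraic functions of bounded complexity on an interval $J$, with $\int_J\omega=O(1)$. Suppose that $G-F_i$ has two zeros, counted with multiplicity, in an interval $I_i\subset J$, and that the $I_i$ are disjoint. Fix $\xi\in J$ and put $a_{ik}=|F_i(\xi)-F_k(\xi)|$. Then it is impossible that
$\sup_J|F_i'-F_k'|/\omega\ll a_{ik}$ for all $i\ne k$.
\end{lemma}
\begin{proof}
Suppose that this holds. Let $y_i$ be a zero of $G'-F_i'$ that lies weakly between the two zeros in $I_i$. The function $\psi_k=|G'-F_k'|/\omega$ has $O(1)$ intervals of monotonicity, and $\psi_k(y_i)\ll a_{ik}$ for $i\neq k$.

Let $i,l,k$ be distinct, and suppose that $\psi_k$ is monotone between $y_i$ and $y_l$. On that interval $G-F_k$ varies by $\ll\max(a_{ik},a_{lk})$, and so do $F_i-F_k$ and $F_l-F_k$. The interval contains a point where $G=F_i$ and a point where $G=F_l$. Hence $a_{il}\ll\max(a_{ik},a_{lk})$.

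By Ramsey's theorem for triples and the bound on the number of intervals of monotonicity, we may pass to a subsequence in which the $y_i$ are monotone, $\psi_1$ is monotone between $y_2$ and $y_3$, and $\psi_3$ is monotone between $y_1$ and $y_2$. Then $a_{12},a_{23}\ll a_{13}$, which contradicts the triangle inequality.
\end{proof}

If $\delta(e/g,J_s)>0$, then $g$ has lenses whose chosen points lie in $J_s$ on both sides of $x$. Since lenses do not overlap, the interval of $e$ is then contained in $J_s$.

\begin{corollary}\label{cor:star}
Suppose that $\delta(e/g,J_s)>0$ and that $f$ is analytic near $J_s$. Among any infinitely many conjugates $e_i=(f_i,g,x_i)$ of $e$ over $(g,J_s)$, there are two for which $f_i-f_k$ has at least $j-1$ zeros near $J_s$.
\end{corollary}
\begin{proof}
Otherwise we may assume, by Ramsey's theorem, that the $f_i$ are distinct and that all their differences have exactly $p\le j-2$ zeros near $J_s$. By Lemma~\ref{lem:zeros}, such a difference $h$ is close to a monomial $a(z-x)^p$ on a disc of radius $\gg|J_s|$. So $|h^{(p)}|\asymp|a|$ and $|h^{(p+1)}|\ll|a|/|J_s|$ on $J_s$. By Rolle's theorem, $(g-f_i)^{(p)}$ has two zeros in the interval of $e_i$. This contradicts Lemma~\ref{lem:rolle}, applied on the part of $J_s$ where $g$ is defined, with $G=g^{(p)}$, $F_i=f_i^{(p)}$ and $\omega=1/|J_s|$.
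\end{proof}

We say that an arc $f$ is \emph{tame up to time $b$} if, for all $s\le b$ and all $z\in\mathbb C$,
\[
z\text{ is near }J_s\quad\Longrightarrow\quad\delta(J_s/f,z)=0 .
\]
Informally, the windows visited by $f$ do not accumulate geometrically at a point.

\begin{lemma}\label{lem:tame}
If $\delta(e/g,J_b)>0$, then $f$ is tame up to time $b$. The same holds with $f$ and $g$ interchanged.
\end{lemma}
\begin{proof}
Suppose that $z$ is near $J_s$ and $\delta(J_s/f,z)>0$. Decrease $s$ slightly, so that $|x-z|\le|J_s|$ by \eqref{eq:shrink}, and replace $z$ by its real part. Fix $0<\eta<\delta(e/g,J_b)$. After decreasing $s$ further, there is a time $s_0\in[s-\eta,s)$ with $\delta(J_{s_0}/f,z)=0<\delta(J_s/f,z)$.

The conjugates of $J=J_s$ over $(f,z,J_{s_0})$ are disjoint, so they lie on one side of $z$, say the right. Choose an independent one between $z$ and $J$, and let $z^*$ be its left endpoint. Put $B=(J_{s_0},z^*)$. Then $\delta(J/B,f)>0$. Also $\delta(e/B,g,J)>0$, because $\delta(z^*/J_{s_0})\le\eta$. Take $z^*$ as the origin, so that $J=[\alpha,\beta]$ with $\beta\ge2\alpha>0$. For any $r$, only $O(\log N)$ disjoint intervals of this shape meet $[r/N,rN]$. Hence
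\begin{equation}\label{eq:noscale}
(B,f)\text{ determines no number $r$ with }\alpha\lesssim r\lesssim\beta .
\end{equation}

In particular, every point of $\Sigma(f)$ has modulus $\ll\alpha$ or $\gg\beta$. On the annulus in between, $f$ has a Laurent expansion $\sum_p a_p(f)z^p$, where $p\in\frac1m\mathbb Z$ and $m=D!$. This annulus is one of the $O(1)$ annuli cut out by $\Sigma(f)$, so we may regard $a_p$ as a function of the arc that is definable over $B$.

Let $e_i=(f_i,g,x_i)$ be an indiscernible sequence of distinct conjugates of $e$ over $(B,g,J)$. The $f_i$ are distinct. Fix $i<k$, put $h=f_i-f_k$, and let $M(r)$ be the maximum of $|h|$ over all branches on $|z|=r$. Applying the estimate for $U'/U$ from the proof of Lemma~\ref{lem:zeros} along a chain of $O(1)$ discs, we get $M(2r),M(r/2)=O(M(r))$ well inside the annulus. By Cauchy's estimates, the largest term of the expansion of $h$ at radius $r$ is therefore $\Theta(M(r))$, and its exponent satisfies $|p|=O(1)$.

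\smallskip\noindent\textbf{Case 1:} This exponent $p$ is constant for $\alpha\lesssim r\lesssim\beta$.\\
Then it is constant on $[N^{-c}\alpha,N^c\beta]$ for some $c>0$, and $h/z^p=O(|a_p(h)|)$ on the corresponding annulus. Cauchy's estimates give, for $X\in J$,
\[
|h/X^p|\asymp|a_p(h)|,\qquad |(h/X^p)'|\ll|a_p(h)|\,\omega(X),\qquad
\omega(X)=\frac{(\alpha/X)^{1/m}+(X/\beta)^{1/m}}{X}.
\]
By indiscernibility, $p$ is the same for all pairs. This contradicts Lemma~\ref{lem:rolle}, with $G=g/X^p$ and $F_i=f_i/X^p$.

\smallskip\noindent\textbf{Case 2:} The exponent changes from $p$ to $p'$ in this range.\\
Put $A_{ik}=|a_p(f_i)-a_p(f_k)|$ and $A'_{ik}=|a_{p'}(f_i)-a_{p'}(f_k)|$. Then
\begin{equation}\label{eq:ratio}
\alpha\lesssim(A_{ik}/A'_{ik})^{1/(p'-p)}\lesssim\beta\qquad\text{for all }i<k.
\end{equation}
Say that $f_i$ \emph{knows} $r$ if $(B,f_i)$ determines $\lfloor\log_2r\rfloor$. Let $n_i(r)$ be the number of arcs $f^*$ with $|a_p(f^*)-a_p(f_i)|\le r$. The numbers $\mu=\lg n_i(A_{ik}/3)$ and $\mu'=\lg n_k(A_{ik}/3)$ do not depend on $i<k$, and
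\[
n_i(2A_{ik})\ge n_i(A_{ik}/3)+n_k(A_{ik}/3).
\]
Suppose that $\mu\le\mu'$. Then, for every $c>0$, the count $n_i$ grows by a factor of at least $1+N^{-c}$ around the scale $A_{ik}$. Only $O(N^c\log N)$ dyadic scales have this property, so $f_i$ knows $A_{ik}$. If $\mu<\mu'$, then $\lg n_i$ jumps from $\mu$ to at least $\mu'$ at this scale, so $A_{ik}\asymp A_{il}$ for all $k,l>i$. Symmetric statements hold when $\mu\ge\mu'$, and all of this applies to $A'$ as well.

By \eqref{eq:noscale} and \eqref{eq:ratio}, neither $f_i$ nor $f_k$ knows both $A_{ik}$ and $A'_{ik}$. So, after interchanging $p$ and $p'$ if necessary, $f_i$ knows $A_{ik}$ and $f_k$ knows $A'_{ik}$, and moreover $A_{12}\asymp A_{13}$ and $A'_{13}\asymp A'_{23}$. The triangle inequality gives $A_{23}\lesssim A_{12}$ and $A'_{12}\lesssim A'_{23}$. Hence
\[
A_{23}/A'_{23}\lesssim A_{23}/A'_{12}\lesssim A_{12}/A'_{12}.
\]
But $f_2$ knows both $A_{23}$ and $A'_{12}$. Together with \eqref{eq:ratio}, this contradicts \eqref{eq:noscale}.
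\end{proof}

We record three consequences of tameness. They hold for any triple $e=(f,g,x)$ in which $f$ is defined at $x$ and is tame up to time $t$.
\begin{itemize}
\item[(T1)] If $\delta(J_t/f)>0$, then $f$ is analytic near $J_t$, since $f$ determines the points of $\Sigma(f)$.
\item[(T2)] If $\delta(J_t/B,f)>0$ and $e'$ is an independent conjugate of $e$ over $(B,f)$, then $|x-x'|\gg|J_t(x)|+|J_t(x')|$.
\item[(T3)] Let $f$ branch in $[s,t]$ over $B$, and let $m$ be a constant. Then $e$ has conjugates $e_0,\dots,e_{m-1}$ over $(B,f,J_s)$ whose distances $d_k=|x_k-x|$ satisfy
\[
d_0\gg d_1\gg\dots\gg d_{m-1}\gg|J_t(x)|,\qquad d_k\gg|J_t(x_k)|.
\]
We call these conjugates a \emph{comb} in $[s,t]$. Given a definable function $\rho$, we may also require $\rho(e_k)\le\rho(e)$ for all $k$.
\end{itemize}
To see (T3), choose $s=s_0<\dots<s_m=t$ so that $f$ branches in each $[s_k,s_{k+1}]$. Let $e_k$ be an independent conjugate over $(B,f,J_{s_k})$, and apply (T2) and (D3).

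A comb gives coordinates on the space of arcs. Let $W=(J_t(x),J_t(x_0),\dots,J_t(x_{m-1}))$, so that $\delta(W/J_s)\le(m+1)(t-s)$. Let $\xi$ be the left endpoint of $J_t(x)$. Replace $d_k$ by the comparable number $\operatorname{dist}(\xi,J_t(x_k))$, which is definable from $W$, and put
\begin{equation}\label{eq:Phi}
\Phi(h)=\big(\pi_i\,h^{(i)}(\xi)\big)_{0\le i<m},\qquad \pi_0=1,\quad \pi_{i+1}=\pi_i\sqrt{d_id_{i+1}}.
\end{equation}
The ratio of consecutive terms of the sequence $(\pi_id_k^{m-1-i})_i$ is $\sqrt{d_id_{i+1}}/d_k$. Hence
\begin{equation}\label{eq:dom}
\pi_kd_k^{m-1-k}\gg\pi_id_k^{m-1-i}\qquad\text{for }i\ne k .
\end{equation}
Thus $\Phi$ maps the $m$ directions $(X-x_k)^{m-1}$ very close to the $m$ coordinate axes. This plays the role of the non-coplanarity lemma of~\cite{ERSZ}.

\section{Second step: Reduction to smaller order}\label{sec:reduce}

In this section $j$ varies, and $e=(f,g,x)$ need not be a lens of $\Lambda$. It consists of a conjugate $x$ of the point fixed above and two distinct arcs defined at $x$.

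An element $c$ is \emph{$\eta$-common at time $b$} over $B$ if
\[
\delta(c/B,f,J_b)\le\eta\qquad\text{and}\qquad\delta(c/B,g,J_b)\le\eta .
\]
One should think of $c$ as a cell of a partition of the slab over $J_b$ that contains both $f$ and $g$. Its \emph{gain} is $\delta(c,J_b/B)$, which measures the number of cells. Let $G_b(e/B)$ be the limit, as $\eta\to0$, of the supremum of the gains of $\eta$-common elements. It is nondecreasing in $b$, and it is the same for all conjugates of $e$ over $B$.

Common elements can be \emph{concatenated}. Let $c$ be $\eta$-common at time $s$ over $B$, and let $c'$ be $\eta'$-common at time $t\ge s$ over $(B,c,J_s)$. Then $(c,c')$ is $(\eta+\eta')$-common at time $t$ over $B$, and the gains add. Moreover, adding $c$ to the base lowers each increment of the two profiles after time $s$ by at most $\eta$.

\begin{proposition}\label{prop:twin}
Let $j\ge1$, let $f$ be tame up to time $b<1$, and let $g$ be a conjugate of $f$ over $(B,J_b)$. If $f-g$ has at least $j$ zeros near $J_b$, then
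\[
G_b(e/B)\ge(\gamma_j+1)\,\delta(J_b/B,f).
\]
\end{proposition}

\begin{proposition}\label{prop:main}
Let $j\ge2$ and $b<b^*<1$. Suppose that $f$ and $g$ are tame up to time $b^*$, that both branch in $[b,b^*]$ over $B$, and that $f-g$ has at least $j$ zeros near $J_{b^*}$. Then
\[
G_b(e/B)\ge(\gamma_{j-1}+1)\,\delta(J_b/B,f)+j\,\delta(J_b/B,g).
\]
\end{proposition}

Proposition~\ref{prop:main} implies Proposition~\ref{prop:twin} for the same $j$. Indeed, conjugate arcs are both tame and have the same profile, and $\gamma_{j-1}+j=\gamma_j$. If the profile is not zero, apply Proposition~\ref{prop:main} at an earlier time that leaves an arbitrarily small positive increment. So it suffices to prove Proposition~\ref{prop:twin} for $j=1$, and to deduce Proposition~\ref{prop:main} for $j$ from Proposition~\ref{prop:twin} for $j-1$.

\begin{proof}[Proof of Proposition~\ref{prop:twin} for $j=1$]
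Write $J=J_b$ and $\tau=\delta(J/B,f)$, and let $\xi$ be the left endpoint of $J$. Let $c$ be given by Lemma~\ref{lem:nest} over $(B,J)$, applied to the vectors $(f^{(i)}(\xi)|J|^i)_{i\le d}$ and $(g^{(i)}(\xi)|J|^i)_{i\le d}$. Then $c$ is $0$-common.

Take an independent conjugate $(f',g')$ of $(f,g)$ over $(B,J,c)$ with $r:=\|f'-g'\|_J\gtrsim\|f-g\|_J$. Both $\|f'-f\|_J$ and $\|g'-f\|_J$ are $\lesssim r$. By Lemma~\ref{lem:zeros}, $|(f'-g')^{(i)}(\xi)||J|^i\asymp r$ for some $i\ge1$. The same then holds for $f^\circ-f$, where $f^\circ$ is one of $f',g'$. So $f^\circ-f$ has a zero near $J$, and by tameness $(f,f^\circ)$ determines $J$. Hence
\[
\delta(f^\circ/B)\ge\delta(f^\circ,J,c/B,f)=\tau+\delta(f^\circ/B,J,c).
\]
It follows that $\delta(c,J/B)=\delta(f^\circ/B)+\tau-\delta(f^\circ/B,J,c)\ge2\tau$, as required.
\end{proof}

For the rest of the section, assume the hypotheses of Proposition~\ref{prop:main}, and assume Proposition~\ref{prop:twin} for $j-1$.

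\subsection{The partners of one arc}

For $z\in\Sigma(f)\cup\Sigma(g)\cup Z(f,g)$, call $\sup\{s:z\text{ is near }J_s\}$ an \emph{exceptional time}. There are $O(1)$ such times. An interval $[s,t]\subset[0,b^*)$ is \emph{regular} if $f$ and $g$ are analytic near $J_s$, and every zero of $g-f$ near $J_s$ is at distance $\ll|J_t|$ from $x$. By (T1) and \eqref{eq:shrink}, an interval $[s,t]$ that contains no exceptional time is regular, provided both arcs branch in $[0,t]$.

For a regular interval, let $q\ge j$ be the number of zeros near $J_s$, and let $\theta=\theta(e)=|(g-f)^{(q)}(x)|/q!$. By Lemma~\ref{lem:zeros}, for one choice of sign,
\begin{equation}\label{eq:mono}
\|g-f\mp\theta(z-x)^q\|_r\ll\theta r^q\qquad\text{whenever }|J_t|\lesssim r\lesssim|J_s| .
\end{equation}

\begin{lemma}\label{lem:star}
Let $[s,t]$ be regular, and let $e'=(f',g,x')$ be a conjugate of $e$ over $(g,J_s)$. Put $\Delta=|x-x'|$, $\varrho=\max(\Delta,|J_t(x)|,|J_t(x')|)$ and $\bar\theta=\max(\theta,\theta')$. Then
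$\|f-f'\|_\varrho\lesssim\bar\theta\varrho^q$.

If $\varrho=\Delta$, then $\|f-f'\|_\Delta\asymp\bar\theta\Delta^q$, and $f-f'$ has at least $q-1$ zeros at distance $\lesssim\Delta$ from $x$. If in addition $\theta\asymp\theta'$, then $|(f-f')^{(q-1)}(x)|\asymp\theta\Delta$.
\end{lemma}
\begin{proof}
By \eqref{eq:mono}, on a disc of radius $O(\varrho)$ the function $\pm(f-f')$ equals $\theta'(z-x')^q-\theta(z-x)^q$, up to an error $\ll\bar\theta\varrho^q$. The $(q-1)$-st derivative of this polynomial has modulus $q!\,\theta'\Delta$ at $x$ and $q!\,\theta\Delta$ at $x'$. Now apply Lemma~\ref{lem:zeros}.
\end{proof}

\begin{lemma}\label{lem:advance}
Let $t\le b$, and let $A$ be a base over which $g$ branches in $[b,b^*]$. Then
\[
G_t(e/A)\ge(\gamma_{j-1}+1)\,\delta(J_t/A,f).
\]
The same holds with $f$ and $g$ interchanged.
\end{lemma}
\begin{proof}
We may assume that the right-hand side is positive. Given $\eta>0$, choose an interval $[s,s']\subset[t,b^*)$ without exceptional times, in which $g$ branches over $A$, and with $\delta(J_s/A,g,J_t)\le\eta$. This interval is regular. Let $e'$ be an independent conjugate of $e$ over $A'=(A,g,J_s)$. By (T2) for $g$ and Lemma~\ref{lem:star}, the difference $f-f'$ has at least $j-1$ zeros near $J_s$, and hence near $J_t$.

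Proposition~\ref{prop:twin} for $j-1$ gives an element $c$ that is $\eta$-common for $(f,f',x)$ at time $t$ over $A$, with the desired gain up to $\eta$. Each of $\delta(e/A',c)$ and $\delta(e'/A',c)$ is at most $\delta(e/A')+\eta-\delta(c/A')$. By independence,
\begin{equation}\label{eq:transfer}
2\delta(e/A')\le\delta(c,e,e'/A')\le2\delta(e/A')+2\eta-\delta(c/A').
\end{equation}
So $\delta(c/A')\le2\eta$, and $c$ is $3\eta$-common for $e$ at time $t$.
\end{proof}

Since $\gamma_{j-1}+1\ge j$, this lemma suffices on intervals in which only one arc branches. When both branch, we need a partition of the space of arcs.

\subsection{Partitioning the space of arcs}

A regular interval $[s,t]$ is \emph{flat} over $A$ if every conjugate $e'$ of $e$ over $(A,g,J_s)$ satisfies
\begin{equation}\label{eq:flat}
\sup_{J_s}|(f-f')^{(q)}|\ll\max(\theta,\theta')\,\frac{|J_t(x)|}{|J_s|}.
\end{equation}
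By \eqref{eq:mono}, this forces $\theta\asymp\theta'$. Flatness passes to subintervals and to larger bases.

\begin{lemma}\label{lem:flatgain}
Let $[s,t]\subset[0,b]$ be flat over a base $A\ni J_s$, and suppose that both arcs branch in $[b,b^*]$ over $A$. Then
\[
G_t(e/A)\ge(\gamma_{j-1}+1)\,\delta(J_t/A,f)+j\,\delta(J_t/A,g).
\]
\end{lemma}
\begin{proof}
If $f$ does not branch in $[s,t]$, use Lemma~\ref{lem:advance} with the arcs interchanged. Otherwise fix $\eta>0$ and choose $s\le p<p'<t'<t$ with $p'-p\le\eta$ and $t-t'\le\eta$, so that $f$ branches in $[p,p']$ but not in $[s,p]$. The interval $[s,p]$ is handled by the interchanged Lemma~\ref{lem:advance}, with an error small enough to preserve all our branching assumptions. By concatenation, we may thus assume that $s=p$.

Take a comb $e_k=(f,g_k,x_k)$, $0\le k<q$, in $[p,p']$, with $W$, $\xi$ and $\Phi$ as in \eqref{eq:Phi}. Put $A'=(A,W)$ and $v=\Phi(f)$, and note that $\delta(W/A)=O(\eta)$. Choose a set $V\ni v$, definable over $A'$, with $\lg|V|\le\delta(v/A')+\eta$. Apply Lemma~\ref{lem:tree} to $V$, and add the index of the class of $v$ to $A'$.

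\smallskip\noindent\emph{The chains.}
Put $\mu_k=\theta(e_k)\pi_kd_k^{q-1-k}$. Let $(f',g_k,x')$ be a conjugate of $e_k$ over $(A',g_k)$, and let $v'=\Phi(f')$. Define $\Delta$ and $\varrho$ for this pair as in Lemma~\ref{lem:star}. Both points lie in $J_{p'}(x_k)$, so $\varrho\ll d_k$. By Lemma~\ref{lem:star}, $|(f-f')^{(l)}(x_k)|\lesssim\theta(e_k)\varrho^{q-l}$ for $l<q$, with $\asymp$ when $l=q-1$ and $\varrho=\Delta$. Use Taylor's formula at $x_k$, bounding the remainder by \eqref{eq:flat}. This gives
\[
|(f-f')^{(i)}(\xi)|\lesssim\theta(e_k)\,\varrho\,d_k^{q-1-i}\qquad(0\le i<q),
\]
with $\asymp$ for every $i$ when $\varrho=\Delta$. By \eqref{eq:dom}, we conclude:
\begin{itemize}
\item[($*$)] $\|v-v'\|\lesssim\mu_k\varrho$. If $\varrho=\Delta$, then the $k$-th coordinate of $v-v'$ has modulus $\asymp\mu_k\Delta$, and all the others have modulus $\ll\mu_k\Delta$.
\end{itemize}

\noindent\emph{The cells.}
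Let $R_k$ be $\mu_k|J_{t'}(x_k)|$ rounded to a power of two. Let $\nu_k$ be the first node of diameter at most $R_k$ on the path from the root to $v$. Let $2^{l_k}\le|\nu_k|<2^{l_k+1}$, and let $E_k$ be the first node on this path with fewer than $2^{l_k+1}$ leaves. Add the integers $l_k$ to $A'$. Then $(A',v)$ determines $E_k$. We claim that
\begin{align}
\delta(E_k/A',g_k,J_t(x_k))&=0,\label{eq:E1}\\
\delta(J_{t'}(x_k)/A',g_k,E_k)&=0,\label{eq:E2}\\
\delta(E_k/A',g_k)&\le\lg w_k(E_k).\label{eq:E3}
\end{align}

All conjugates of $R_k$ over the base in \eqref{eq:E1} are $\asymp R_k$, so that base determines $R_k$. For a conjugate of $e_k$ with the same $J_t$ and $R_k$, property ($*$) gives $\|v-v'\|\ll R_k$. By Lemma~\ref{lem:tree}, it has the same node $\nu_k$. This proves \eqref{eq:E1}.

If \eqref{eq:E2} fails, take an independent conjugate of $e_k$ over the base there. By (T2) for $g_k$ and by ($*$), we have $\|v-v'\|\gg\max(R_k,R_k')$. But $\nu_k$ and $\nu_k'$ each contain more than half of $E_k$, so one contains the other. Then $\|v-v'\|\le\max(R_k,R_k')$, a contradiction.

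Distinct conjugates of $E_k$ over $(A',g_k)$ are disjoint, and the node that separates them has diameter larger than $R_k$ and $R_k'$. Hence
\[
\|v-v'\|\gtrsim\max(R_k,R_k')\gg\mu_k\max(|J_t(x_k)|,|J_t(x')|).
\]
By ($*$), we have $\varrho=\Delta$, and the separating node must have label $k$. Corollary~\ref{cor:kraft} now gives \eqref{eq:E3}.

\smallskip\noindent\emph{Counting the cells.}
By \eqref{eq:E2} and \eqref{eq:E3},
\[
\lg w_k(E_k)\ge\delta(J_{t'}(x_k)/A',g_k)\ge\delta(J_t/A,g)-O(\eta).
\]
Let $E=E_{k^*}$ be the deepest of the nodes $E_k$. By \eqref{eq:weights},
\[
\delta(E/A')\ge\delta(v/A')-\lg|E|\ge\sum_k\lg w_k(E_k)-\eta\ge q\,\delta(J_t/A,g)-O(\eta).
\]
Replace $e$ by its conjugate $e_{k^*}$. By \eqref{eq:E1}, the pair $(W,E)$ is $O(\eta)$-common at time $t$. For small $\eta$, the arc $g$ therefore still branches in $[b,b^*]$ over $(A',E)$. Since $(A',f)$ determines $E$, we also have $\delta(J_t/A',E,f)\ge\delta(J_t/A,f)-O(\eta)$. Apply Lemma~\ref{lem:advance} inside the cell, that is, over $(A',E)$. Adding the two gains, using $q\ge j$, and letting $\eta\to0$ completes the proof.
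\end{proof}

\subsection{Most intervals can be made flat}

\begin{lemma}\label{lem:manyflat}
For every $\eps>0$ there are an element $y$ with $\delta(y)\le\eps$, and finitely many intervals in $[0,b]$ with disjoint interiors and total length at least $b-\eps$, such that the following holds. Each interval is flat over $(B,y)$, or else one of the two profiles over $B$ increases on it by at most $\eps$ times its length.
\end{lemma}
\begin{proof}
For each rational $s$, let $\xi_s$ be the left endpoint of $J_s$. Let $c_s$ be the element given by Lemma~\ref{lem:nest}, over the base $J_s$, for the numbers $f(\xi_s)$ and $g(\xi_s)$. (If one of them is undefined, let $c_s$ be empty.) Thus $c_s$ is determined by $(f,J_s)$ and by $(g,J_s)$. Put
\[
B_s=B\cup\{J_r,c_r:r\le s\text{ rational}\},\qquad \Psi(s)=\delta(e/B)-\delta(e/B_s).
\]
The function $\Psi$ is bounded and nondecreasing, and $\delta(J_t,c_t/B_s)\le\Psi(t)-\Psi(s)$ for $s<t$. After time $s$, the profiles have the same increments over $B_s$ as over $B$.

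Almost every $p\in(0,b)$ is non-exceptional and is a point of differentiability of $\Psi$ and of both profiles. If one profile has derivative zero at $p$, then all short intervals around $p$ are of the second kind in the lemma. For the other points $p$ we prove the following claim.
\begin{quote}
There are arbitrarily short intervals $I\ni p$, each with an element $y_I$ of dimension at most $\eps|I|/2$, such that finitely many intervals that are flat over $(B,y_I)$ cover all but an $\eps/2$ fraction of $I$.
\end{quote}
The lemma then follows from Vitali's covering theorem.

Fix such a point $p$. There is a constant $K$, depending on $p$, with the following property. For every integer $M$ and every sufficiently small rational $u>0$, there is a regular interval $I=[t_{-1},t_M]\ni p$, with rational division points $t_l=t_0+lu$, such that on each $[t_{l-1},t_l]$ both profiles increase by at least $u/K$, and $\Psi$ increases by at most $Ku$. We will take $M$ large in terms of $K$ and $\eps$. Write $J^l=J_{t_l}$.

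\smallskip\noindent\emph{Fixing $f$ to high precision.}
For each $1\le l\le M$ we construct a tuple $Y_l$, containing $J^l$, such that
\begin{equation}\label{eq:Ycost}
\delta(Y_l/B,g,J^l)\le2(d+2)Ku,\qquad \delta(Y_l/B_{t_{-1}})\le(d+2)(M+1)Ku,
\end{equation}
and such that every conjugate $e'$ of $e$ over $Y_l$ satisfies
\begin{equation}\label{eq:Yball}
\|f-f'\|_{J^{l-1}}\lesssim\max(\theta,\theta')\,|J^l|^q .
\end{equation}
Let $\rho(e)=|(f-g)(\xi_{t_l})|$, which is $\lesssim\theta|J^l|^q$ by \eqref{eq:mono}. Over $B_{t_{l-2}}$, take a comb $e_0,\dots,e_d$ in $[t_{l-2},t_{l-1}]$ with $\rho(e_k)\le\rho(e)$. Let $Y_l$ consist of $J^l$ and the $d+1$ pairs $(J_{t_l}(x_k),c_{t_l}(e_k))$. The bounds \eqref{eq:Ycost} follow from the bound on the increments of $\Psi$, since $(B,g,J^l)$ determines the elements of $B_{t_{l-2}}$.

Let $\zeta_k$ be the left endpoint of $J_{t_l}(x_k)$. A conjugate $e'$ comes with a conjugate comb that has the same $Y_l$. Lemma~\ref{lem:nest} therefore gives
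\[
|(f-f')(\zeta_k)|\lesssim\max(\rho(e),\rho(e'))\qquad\text{for every }k.
\]
If $f\ne f'$, then $f-f'$ has at most $d$ zeros near $J^{-1}$. So for some $k$, none of them is at distance $\asymp d_k$ from $x$. For this $k$, Lemma~\ref{lem:zeros} gives
\[
|(f-f')(\zeta_k)|\asymp\|f-f'\|_{d_k}\ge\|f-f'\|_{J^{l-1}}.
\]
This proves \eqref{eq:Yball}.

\smallskip\noindent\emph{Records.}
Put $\lambda_l=\log(|J^{l-1}|/|J^l|)$ for $1\le l\le M$, so that $\exp(-\lambda_l)\ll1$. Call $l$ a \emph{record} if $\lambda_l/\lambda_i$ exceeds every ordinary real number for all $1\le i<l$. We claim that the number of records is $O_K(\sqrt M)$.

Let $A=(B_{t_{-1}},J^0)$. Choose a set $X\ni f$ of arcs analytic near $J^0$, definable over $A$, with $\lg|X|\le\delta(f/A)+u$. Measure distances in $X$ by $\|\cdot\|_{J^0}$, centered at the left endpoint of $J^0$. For a record $l$, put
\[
r_l=\theta|J^0|^q\exp(-\lambda_l),\qquad m_l=\lg\big|\{f^*\in X:\|f^*-f\|_{J^0}\le r_l\}\big| .
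\]
By Lemma~\ref{lem:zeros}, passing from $J^{l-1}$ to $J^0$ increases the norm of a difference of arcs by a factor $\lesssim\exp(d(\lambda_1+\dots+\lambda_{l-1}))$. Since $q\ge2$ and $l$ is a record, \eqref{eq:Yball} yields
\begin{equation}\label{eq:inball}
\|f-f'\|_{J^0}\ll r_l\qquad\text{for all conjugates $e'$ of $e$ over $Y_l$ with }\theta'\le\theta .
\end{equation}
Applying this to an independent conjugate over $(A,Y_l)$, we get $m_l\ge\delta(f/A,Y_l)$. By \eqref{eq:Ycost}, all the numbers $m_l$ thus lie in an interval of length $O_K(Mu)$.

Put $l^\circ=\lceil\sqrt M\rceil$, $J^\circ=J^{l^\circ}$ and $R=\lceil3(d+2)K^2\rceil$. The claim will follow once we show that
\begin{equation}\label{eq:drop}
m_l\ge m_{l'}+\sqrt M\,u/K\qquad\text{for records $l\ge l^\circ$ and $l'>l+R$.}
\end{equation}
By \eqref{eq:Ycost}, we have $\delta(J^{l+R}/A,Y_l,g)\ge Ru/K-2(d+2)Ku>0$. Let $e'$ be an independent conjugate of $e$ over $(A,Y_l,g)$ with $\theta'\le\theta$. By (T2) and Lemma~\ref{lem:star}, the difference $f-f'$ has a zero near $J^\circ$, and
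\[
\|f-f'\|_{J^\circ}\gtrsim\theta|J^{l+R}|^q\gg r_{l'},
\]
because $l'$ is a record. Choose $f^*\in X$ within distance $r_{l'}$ of $f$, with $\delta(f^*/A,e,e')=m_{l'}$. By Lemma~\ref{lem:zeros}, $f^*-f'$ also has a zero near $J^\circ$. By tameness, $(f',f^*)$ determines $J^\circ$. Hence
\[
\delta(f^*/A,f')=\delta(J^\circ/A,f')+\delta(f^*/A,f',J^\circ)\ge\sqrt M\,u/K+m_{l'}.
\]
On the other hand, order $X$ by distance from $f'$. By \eqref{eq:inball}, all the arcs up to $f^*$ in this order are within distance $r_l$ of $f$. So $\delta(f^*/A,f')\le m_l$. This proves \eqref{eq:drop}, and with it the bound on the number of records.

\smallskip\noindent\emph{Conclusion.}
For each record $l$, the tuple $Y_l$ lies in a set of size $N^{O_K(u)}$ that is definable over $(B,g,J^l)$. Let $y_I$ list the positions of these tuples in their sets. Then $\delta(y_I)=O_K(\sqrt M\,u)$.

If $l$ is not a record, then $\lambda_l=O(\lambda_i)$ for the last record $i<l$. So the monotone function $s\mapsto\lambda_i^{-1}\log|J_s|$ varies by a bounded amount on $[t_{l-1},t_l]$. Apart from a set of arbitrarily small length, this interval is therefore covered by finitely many intervals $[s,t]$ with $|J_t|/|J_s|\ge\exp(-\lambda_i)$. A conjugate $e'$ of $e$ over $(B,y_I,g,J_s)$ is also a conjugate over $Y_i$. By \eqref{eq:Yball} and Cauchy's estimates,
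\[
\sup_{J_s}|(f-f')^{(q)}|\lesssim\max(\theta,\theta')\exp(-q\lambda_i).
\]
Since $q\ge2$, the interval $[s,t]$ is flat. We have omitted only $[t_{-1},t_0]$ and the intervals of the records, whose total length is $O_K(\sqrt M\,u)$. As $|I|=(M+1)u$, taking $M$ large completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Apply Lemma~\ref{lem:manyflat} with $\eps$ smaller than the increments of both profiles on $[b,b^*]$, and add $y$ to the base. The increment of the profile of $f$ on $[s,t]$ drops by $\delta(y/B,f,J_s)-\delta(y/B,f,J_t)$. These drops sum to at most $\eps$ over disjoint intervals, and the same is true for $g$.

Now treat the intervals from left to right, adding to the base the window at the start of each one. On a flat interval use Lemma~\ref{lem:flatgain}. On any other interval use Lemma~\ref{lem:advance}, for the arc whose profile has the larger increment. The number of intervals is fixed, so the errors in these steps can be made arbitrarily small. Concatenation gives an $O(\eps)$-common element at time $b$ whose gain is at least
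\[
(\gamma_{j-1}+1)\,\delta(J_b/B,f)+j\,\delta(J_b/B,g)-O(\eps).
\]
Let $\eps\to0$.
\end{proof}

\section{Last step: Proof of Theorem \ref{thm:lens}}\label{sec:finish}

We return to the lens $e\in\Lambda$ of order $j$ fixed in Section~\ref{sec:prelim}. Let $b_f=\inf\{s:\delta(e/f,J_s)=0\}$, and define $b_g$ similarly. Both are positive by \eqref{eq:contra}, and we may assume that $b_f\le b_g$. By Lemma~\ref{lem:tame}, both arcs are tame up to any time before $b_f$.

Fix a small $\eps>0$ and a time $b\in(b_f-\eps,b_f)$. Then $\delta(J_b/f)\ge\delta(e/f)-\eps>0$, so $f$ is analytic near $J_b$. Fix $b^*\in(b,b_f)$ such that $f$ branches in $[b,b^*]$.

\medskip\noindent\textbf{Case 1:} For some conjugate $f'\ne f$ of $f$ over $J_b$, the difference $f-f'$ has at least $j$ zeros near $J_b$.

The gain of an $\eta$-common element is at most $\delta(f,J_b)+\eta\le1+\eta$. So Proposition~\ref{prop:twin} gives
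\[
1\ge(\gamma_j+1)(\delta(e/f)-\eps).
\]
For small $\eps$, this contradicts \eqref{eq:contra}.

\medskip\noindent\textbf{Case 2:} There is no such conjugate.

We first show that
\begin{equation}\label{eq:uptob}
G_b(e)\ge(\gamma_{j-1}+1)\,\delta(J_b/f)+j\,\delta(J_b/g)-O(\eps).
\end{equation}
If $g$ does not branch in $[0,b]$, put $b_1=0$. Otherwise choose $b_1<b$ with $0<\delta(J_b/g,J_{b_1})\le\eps$. In the latter case, both arcs are analytic near $J_{b^*}$, this window contains the interval of $e$, and both arcs branch in $[b_1,b^*]$. So Proposition~\ref{prop:main} applies up to time $b_1$.

Let $A$ consist of $J_{b_1}$ and the resulting common element, if there is one. Take its error so small that $\delta(e/A,g,J_b)>0$. Choose an infinite sequence of pairwise independent conjugates of $e$ over $(A,g,J_b)$. By Corollary~\ref{cor:star}, two of them have first arcs whose difference has at least $j-1$ zeros near $J_b$. Proposition~\ref{prop:twin} and the computation \eqref{eq:transfer} give
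\[
G_b(e/A)\ge(\gamma_{j-1}+1)\,\delta(J_b/A,f).
\]
Concatenation proves \eqref{eq:uptob}.

Let $c$ be $\eta$-common at time $b$, with gain at least $G_b(e)-\eps$. Here $\eta\le\eps$ is so small that $f$ still branches in $[b,b^*]$ over $B=(c,J_b)$. Take a comb $e_0,\dots,e_{j-1}$ in $[b,b^*]$ over $B$, with $W$, $\xi$ and $\Phi$ as in \eqref{eq:Phi}. Put $B'=(B,W)$ and $v=\Phi(f)$. By the assumption of this case, $\Phi$ is injective on the conjugates of $f$ over $B'$, so $(B',v)$ determines $f$. Apply Lemma~\ref{lem:tree} to a set $V\ni v$, definable over $B'$, with $\lg|V|\le\delta(v/B')+\eps$. Add the index of the class of $v$ to $B'$.

Consider infinitely many conjugates of $v$ over $(B',g_k)$, and extend them to conjugates of $e_k$. By Corollary~\ref{cor:star}, two of them have first arcs whose difference $h$ has $j-1$ zeros near $J_{b^*}(x_k)$. By the assumption of this case, $h$ has no other zero near $J_b$. Lemma~\ref{lem:zeros} then gives $|h^{(i)}(\xi)|\asymp a\,d_k^{j-1-i}$ for some $a>0$ and all $i<j$. By \eqref{eq:dom}, the two leaves are separated at a node with label $k$. Corollary~\ref{cor:kraft} now yields
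\[
\lg w_k(v)\ge\delta(v/B',g_k)=\delta(e_k/B',g_k)\ge\delta(e/g,J_b)-O(\eps).
\]
Summing over $k$ and using \eqref{eq:weights}, we get $\delta(e/B)\ge\delta(v/B')\ge j\,\delta(e/g,J_b)-O(\eps)$. Together with \eqref{eq:uptob}, this gives
\[
1+\eta\ge\delta(c,J_b)+\delta(e/B)\ge(\gamma_{j-1}+1)\,\delta(e/f)+j\,\delta(e/g)-O(\eps).
\]
Since $\gamma_{j-1}+1+j=\gamma_j+1$, this contradicts \eqref{eq:contra} for small $\eps$. Theorem~\ref{thm:lens} is proved. \qed

\section{Cutting bounds}\label{sec:cut}

We now prove Theorem~\ref{thm:cut}. Put $j=k+1$.

\subsection{The upper bound}

Consider the finitely many lenses of order $j$ whose intervals are minimal. Choose one whose right endpoint is leftmost, cut both of its arcs above that endpoint, discard all lenses that overlap it, and repeat. The interval of a discarded lens contains this endpoint, so the lens is cut on one of its arcs. Hence no two of the final pieces meet $j$ times. The chosen lenses are pairwise non-overlapping and each costs two cuts, so Theorem~\ref{thm:lens} gives the stated bound.

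\subsection{The lower bound}

We use the usual grid construction, adapted to degree $j$. For a large integer $t$, take as red curves the graphs of all polynomials $\sum_{i<j}a_iX^i$ with integer coefficients $|a_i|\le2^jt^{j-i}$. Take as blue curves the graphs of all polynomials $X^j+\sum_{i<j}b_iX^i$ with integer coefficients $|b_i|\le2^{j+1}t^{j-i}$. There are $n=\Theta(t^{\gamma_j})$ curves, and a constant fraction of them are red.

For each red $f$ and each multiple $\xi$ of $j$ in $[0,t-j]$, the polynomial
\[
g=f+(X-\xi)(X-\xi-1)\cdots(X-\xi-j+1)
\]
is blue, and it crosses $f$ at $j$ points over $[\xi,\xi+j-1]$. A curve and a value of $\xi$ determine at most one of these lenses, so they are pairwise non-overlapping. Each of them needs its own cut, and there are $\Omega(nt)=\Omega(n^{1+1/\gamma_j})$ of them. \qed

\section{Discussion}

\paragraph{The loss of $n^\eps$.}
The proof uses compactness, so it gives no explicit dependence of the constant on $\eps$. We do not know whether $n^\eps$ can be replaced by a power of $\log n$. The cuts themselves are found by the greedy rule of Section~\ref{sec:cut}.

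\paragraph{More general curves.}
The proof does not use polynomial partitioning. Algebraicity enters only through the boundedness of the number of singular points, zeros and intervals of monotonicity, the bounded valency in Lemma~\ref{lem:zeros}, and the expansions in Lemma~\ref{lem:tame}. It would be interesting to identify the families of analytic curves for which Theorem~\ref{thm:cut} remains true. Some restriction is needed, because arcs that pairwise meet at most three times may require $\Omega(n^2)$ cuts to become pseudo-segments~\cite{TT}.

\end{document}
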